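\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\jr}{\langle r\rangle}
\newcommand{\jx}{\langle x\rangle}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\proof}{\noindent{\bf Proof.\ }}
\newcommand{\ebox}{\hfill$\square$\medskip}

\title{Global solutions for quasilinear wave equations with a Coulomb potential and without the null condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An arbitrarily weak repulsive Coulomb potential removes the need for the null condition on the quasilinear terms of wave equations in three space dimensions. All sufficiently small compactly supported data, with no symmetry, give global solutions, also for systems with distinct speeds. The result fails for faster decaying potentials, and the critical strength of the potential is computed from the radiation field. The proof combines weighted energy estimates with the conservation laws of the reduced Ostrovsky equation.
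\end{abstract}

\section{Introduction}

We begin with the model problem
\begin{equation}\label{John}
(\partial_t^2-\Delta+V)u=2\,\partial_tu\,\partial_t^2u\quad\mbox{on }[0,\infty)\times\R^3,
\qquad V(x):=\gamma\jx^{-\alpha}.
\end{equation}
When $\gamma=0$, arbitrarily small smooth data can blow up (John \cite{John81}). The null condition of Christodoulou \cite{Chr86} and Klainerman \cite{Kl86} excludes nonlinearities of this kind. When $\alpha=0$ and $\gamma>0$, the equation is of Klein--Gordon type, and small solutions are global without any null condition (Klainerman \cite{Kl85}, Shatah \cite{Sh85}). In this paper we locate the boundary between the two behaviors. It is the Coulomb rate $\alpha=1$.

The mechanism is seen in H\"ormander's asymptotic equation. Let $\alpha=1$, $x=r\omega$, $q=r-t$, $s=\log t$ and $U=\partial_q(ru)$. Near the light cone, a quadratic quasilinear equation reduces formally to
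\begin{equation}\label{RO}
\Big(U_s+\frac{G(\omega)}2UU_q\Big)_q=\frac\gamma2U,
\end{equation}
and the null condition is $G\equiv0$. For $\gamma=0$ this is Burgers' equation. For $\gamma>0$ it is the reduced Ostrovsky equation, which is completely integrable. With $\varphi:=(1-3GU_{qq}/\gamma)^{1/3}$, it conserves
\begin{equation}\label{laws}
\int U^2dq,\qquad\int(\varphi-1)^2(\varphi+2)\,dq,\qquad\int\varphi_q^2\varphi^{-3}dq.
\end{equation}
Grimshaw and Pelinovsky \cite{GP} used these integrals to obtain global solutions of \eqref{RO} when $\varphi>0$ (see also \cite{BS}). We show that they are almost conserved along each ray of the three dimensional problem. They do not give time integrable decay, but they keep $|u''|$ of size $1/t$, and this is enough for the energy method.

\subsection{The Cauchy problem for systems}

For $u=(u_1,\dots,u_D)$ and pairwise distinct speeds $c_I>0$, we study
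\begin{equation}\label{P}
\left\{\begin{array}{l}
(\partial_t^2-c_I^2\Delta+V)u_I=F_I:=B_I(u')+Q_I(u',u''),\quad 1\le I\le D,\\
u(0,\cdot)=f,\quad\partial_tu(0,\cdot)=g,
\end{array}\right.
\end{equation}
with $V$ as in \eqref{John} and
\[
B_I=\sum B_I^{JKjk}\partial_ju_J\partial_ku_K,\qquad
Q_I=\sum Q_I^{JKjkl}\partial_ju_J\partial_k\partial_lu_K .
\]
The coefficients are real constants, $0\le j,k,l\le3$, and $\partial_0=\partial_t$. We assume the usual symmetry, and the null condition for the semilinear self-interactions only:
\begin{equation}\label{hyp}
Q_I^{JKjkl}=Q_K^{JIjlk},\qquad
\sum_{j,k}B_I^{IIjk}\xi_j\xi_k=0\ \mbox{ if }\ \xi_0^2=c_I^2(\xi_1^2+\xi_2^2+\xi_3^2).
\end{equation}
No null condition is imposed on $Q$.

\begin{theorem}\label{T1}
Let $0<\alpha\le1$ and $R_0,\gamma_0>0$, and assume \eqref{hyp}. There are constants $c,C>0$ with the following property. If $0<\gamma\le\gamma_0$, if $f,g$ are smooth and supported in $|x|\le R_0$, and if
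\[
\ep:=\|f\|_{H^{21}}+\|g\|_{H^{20}}\le c\gamma,
\]
then \eqref{P} has a unique global solution $u\in C^\infty([0,\infty)\times\R^3)$, and
$|u'|+|u''|\le C\ep\gamma^{-1/2}\jx^{-1}$.
\end{theorem}

For $V=0$, global existence was proved by Sideris and Tu \cite{ST} when $Q$ also satisfies the null condition. Lindblad, Nakamura and Sogge \cite{LNS} gave a short proof based on weighted energy estimates and tangential derivatives. Their proof avoids the Lorentz boosts, which makes it a suitable starting point here. Without the null condition, shocks form when $V=0$ (see \cite{Chr07,Speck}).

Global solutions beyond the null condition are known under forms of the weak null condition \cite{LR,Al03,Li08,Keir}. We take from Alinhac \cite{Al03} and Lindblad \cite{Li08} the scheme in which slowly growing energies justify an asymptotic equation, which in turn gives sharp decay. For equations that violate even the weak null condition, Yu \cite{Yu} constructed special global solutions. Abbrescia, Speck and Yu \cite{ASY} proved global existence for spherically symmetric Euler flows whose data have a signed $1/r$ tail. Theorem \ref{T1} concerns instead all small compactly supported data. We know of no earlier result of this kind with a potential that tends to zero.

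\subsection{The critical potential}

In the next two theorems $D=1$, $c_1=1$ and $B=0$. We put
\begin{equation}\label{G}
G(\omega):=\sum Q^{jkl}\hat\omega_j\hat\omega_k\hat\omega_l,\qquad\hat\omega:=(-1,\omega),\quad\omega\in\mathbb S^2 .
\end{equation}
We call $Q$ isotropic if
\begin{equation}\label{iso}
Q=k_1u_tu_{tt}+k_2u_t\Delta u+k_3\nabla u\cdot\nabla u_t .
\end{equation}
In this case $G=-(k_1+k_2+k_3)$.

Let $f,g$ be smooth and supported in $|x|\le R_0$, and let $u^0$ be the free wave with these data. It is supported in $|r-t|\le R_0$, and
\begin{equation}\label{Fried}
ru^0(t,r\omega)=\cF(r-t,\omega)+O(1/t)\quad\mbox{as }t\to\infty,
\end{equation}
together with all derivatives in $(t,r,\omega)$. Here $\cF$ is the Friedlander radiation field \cite[Section 6.2]{Ho}. We put
\[
\kappa_*:=3\max_{q,\omega}\,G(\omega)\,\partial_q^3\cF(q,\omega).
\]
This number is positive unless the null condition holds or $f=g=0$.

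\begin{theorem}\label{T2}
Let $\alpha=1$ and $\gamma=\kappa\ep$ with $\kappa>0$ fixed. Consider \eqref{P} with the data $(\ep f,\ep g)$.

(1) If $\kappa>\kappa_*$, then the solution is global for all small $\ep>0$, and $\jx(|u'|+|u''|)\le C\ep^{1/2}$.

(2) If $\kappa<\kappa_*$, there are $\delta,A>0$ such that, for all small $\ep>0$, no smooth solution on $[0,e^{A/\ep}]$ satisfies $\jx(|u'|+|u''|)\le\delta$.

(3) If $\kappa<\kappa_*$, $Q$ is isotropic and $f,g$ are radial, then the solution blows up before the time $e^{A/\ep}$ for all small $\ep>0$.
\end{theorem}

\begin{theorem}\label{T3}
Let $\alpha>1$ and $\gamma>0$. Let $Q$ be isotropic with $G\ne0$. There are radial $f,g\in C_0^\infty(\R^3)$ and $A>0$ such that the solution with the data $(\ep f,\ep g)$ blows up before the time $e^{A/\ep}$ for all small $\ep>0$.
\end{theorem}

Thus, for $\gamma>0$, all small solutions of \eqref{John} are global if and only if $\alpha\le1$, and the condition $\ep\le c\gamma$ in Theorem \ref{T1} has the optimal form when $\alpha=1$. The formula for $\kappa_*$ is a counterpart of the John--H\"ormander formula for the lifespan \cite[Section 6.5]{Ho}, which involves the second derivative of $\cF$. For nonradial data below the threshold we prove only the loss of the bound in (2), and not the formation of a singularity. The case $\kappa=\kappa_*$ is left open.

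\subsection{Notation}

We write $\jr=(1+r^2)^{1/2}$ and $S_t=[0,t]\times\R^3$. The rotation fields are denoted by $\Omega$, and $S=t\partial_t+r\partial_r$. The symbol $Z^\beta$ is a product of $|\beta|$ fields from $\partial$ and $\Omega$, with the $\partial$'s on the left. Its \emph{type} $\tau(\beta)$ is the pair formed by $|\beta|$ and the number of $\Omega$'s. Types are ordered lexicographically. We put $|Z^{\le k}v|=\sum_{|\beta|\le k}|Z^\beta v|$. By finite propagation speed, smooth solutions vanish for $r\ge R_0+t\max c_I$.

Fix $0<d\le1/4$ so small that the cones
\[
\Lambda_I:=\{t\ge1,\ |r-c_It|\le2dc_It\}
\]
are disjoint. Let $\Lambda_I'$ be defined in the same way with $d$ in place of $2d$. Let $0\le\chi_I\le1$ be a smooth function of $r/t$ which is supported in $\Lambda_I$ and equals $1$ on $\Lambda_I'$.

When one component $u_I$ is discussed, we rescale $t$ so that $c_I=1$ and drop the index $I$. This only multiplies $\gamma$ and the coefficients by fixed constants. Then $G$ is defined by \eqref{G} with $Q_I^{IIjkl}$, and we put
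\begin{gather*}
p=r+t,\quad q=r-t,\quad\partial_p=\tfrac12(\partial_r+\partial_t),\quad\partial_q=\tfrac12(\partial_r-\partial_t),\\
w^\beta=rZ^\beta u_I,\quad w=ru_I,\quad U=w_q,\quad Y=U_{qq},\\
b=\frac G{2r},\quad\nu=\frac V2,\quad a=\frac b\nu,\quad\varphi=(1-3aY)^{1/3},\quad\cR=2U_p+bUU_q-\nu w .
\end{gather*}
The norm $\|\cdot\|$ without a subscript is that of $L^2(dr)$ on $\Lambda_I$, for fixed $t$ and $\omega$. Implicit constants never depend on $\ep$, $\gamma$, $\omega$ or the length of the time interval.

Section 2 collects the estimates for Theorem \ref{T1}, which is proved in Section 3. Sections 4 and 5 do the same for Theorems \ref{T2} and \ref{T3}. The appendix treats wave breaking for \eqref{RO}.

\section{Several estimates for Theorem \ref{T1}}

\subsection{Weighted energy estimates}

Let $0<\eta\le\alpha\le1$. For smooth functions $h_I^{Kkl}=h_K^{Ilk}$, put
\[
(P_hv)_I:=(\partial_t^2-c_I^2\Delta+V)v_I-\sum h_I^{Kkl}\partial_k\partial_lv_K .
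\]
With $|\tilde\partial v|:=|v'|+|v|/\jr$, we define
\begin{multline*}
E[v](t):=\sup_{s\le t}\big\||\tilde\partial v(s)|+V^{1/2}|v(s)|\big\|_{L^2(\R^3)}\\
+\|\jr^{-(1+\eta)/2}\tilde\partial v\|_{L^2(S_t)}+\|\jr^{-1/2}V^{1/2}v\|_{L^2(S_t)}.
\end{multline*}
Let $\|\cdot\|_{*,t}$ be the norm of the sum space $L^1((0,t),L^2)+\jr^{-(1+\eta)/2}L^2(S_t)$. The next lemma is the estimate of Keel, Smith and Sogge \cite{KSS} and Metcalfe and Sogge \cite{MS}, with the potential added.

\begin{lemma}\label{LE}
If $\sup|h|$ is small, and $v$ is smooth with bounded support in $S_t$, then
\[
E[v](t)\lesssim E[v](0)+\big\||P_hv|+(|h'|+|h|/\jr)|v'|\big\|_{*,t}.
\]
\end{lemma}

\proof
Put $\psi=1-(1+r)^{-\eta}$. First let $h=0$, and consider one component, with speed $c$. Apart from terms at the times $0$ and $t$, the multiplier $\psi v_r+(\psi'/2+\psi/r)v$ produces the integral of
\[
c^2\psi'v_r^2+c^2\frac\psi r(|\nabla v|^2-v_r^2)-\frac{c^2}4\Big(\psi'''+\frac4r\psi''\Big)v^2-\frac12\psi V'v^2 .
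\]
We have $\psi/r\ge\psi'$ and $-(\psi'''+4\psi''/r)\ge\eta r^{-1}(1+r)^{-2-\eta}$. Moreover $V'\le0$, and $-\psi V'\gtrsim V/r$ for $r\ge1$. Hence this expression dominates
\[
\jr^{-1-\eta}|\nabla v|^2+r^{-1}\jr^{-2-\eta}v^2+\jr^{-1}Vv^2 .
\]
The multiplier $-\psi'v$ produces $\psi'(v_t^2-c^2|\nabla v|^2-Vv^2)+\frac{c^2}2(\Delta\psi')v^2$, so a small multiple of it supplies the term $\jr^{-1-\eta}v_t^2$. Adding a large multiple of the multiplier $v_t$, and using Hardy's inequality, we control the terms at the times $0$ and $t$.

We use the same combination for all the components. It is bounded by $C|\tilde\partial v|$. By the symmetry of $h$, integration by parts turns the terms containing $h$ into $O(\sup|h|)E[v]^2$ and the integral of $O((|h'|+|h|/\jr)|v'||\tilde\partial v|)$. Since $\int_{S_t}|F||\tilde\partial v|\le\|F\|_{*,t}E[v](t)$, the lemma follows.
\ebox

\subsection{Sobolev type estimates and tangential derivatives}

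\begin{lemma}\label{Sob}
(1) If $\varrho$ is a power of $\jr$, then
\[
\sup_x\jr^2\varrho|v|^2+\sup_\omega\int_0^\infty\jr^2\varrho|v(r\omega)|^2dr\lesssim\int_{\R^3}\varrho|Z^{\le2}v|^2dx .
\]
(2) For any function $z(t,r)$,
\[
p|z_{pp}|+|q||z_{qq}|\lesssim|\partial_{t,r}Sz|+|\partial_{t,r}z|+p|z_{pq}| .
\]
(3) We have
\[
r\partial_jv=\hat\omega_j(rv)_q+e_j,\qquad r\partial_k\partial_lv=\hat\omega_k\hat\omega_l(rv)_{qq}+e_{kl}.
\]
Here $e_j$ is a linear combination of $(rv)_p$, $v$, $\Omega v$, and $e_{kl}$ is one of $(rv)_{pp}$, $(rv)_{pq}$, $\partial v$, $\partial\Omega v$. The coefficients are smooth functions of $\omega$ alone.
\end{lemma}

\proof
(1) is the Sobolev inequality on the unit ball, on $\mathbb S^2$, and on $[R,R+1]\times\mathbb S^2$. For (2), which is due to Klainerman and Sideris \cite{KS}, we differentiate $Sz=pz_p+qz_q$ in $p$ and in $q$. Finally, (3) follows from $\partial_t=\partial_p-\partial_q$, $\partial_r=\partial_p+\partial_q$ and $\nabla=\omega\partial_r-r^{-1}\omega\wedge\Omega$.
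\ebox

\subsection{Commutator estimates}

Let $u$ solve \eqref{P}, and put $h_I^{Kkl}:=\sum Q_I^{JKjkl}\partial_ju_J$. Then
\[
P_hZ^\beta u=N_\beta+[V,Z^\beta]u,\qquad
N_{\beta,I}:=Z^\beta F_I-\sum h_I^{Kkl}\partial_k\partial_lZ^\beta u_K .
\]

\begin{lemma}\label{Com}
Let $\tau=\tau(\beta)$ and $n=|\beta|$. We have $|[V,Z^\beta]u|\lesssim V\jr^{-1}|Z^{\le n-1}u|$ and
\begin{equation}\label{N}
|N_\beta|\lesssim(|u'|+|u''|)\sum_{\tau(\beta')\le\tau}|\partial Z^{\beta'}u|+\sum|\partial Z^{\beta'}u||\partial Z^{\beta''}u| .
\end{equation}
In the last sum $\beta'$ and $\beta''$ have types less than $\tau$, $|\beta'|+|\beta''|\le n+1$, and the product $\partial Z^{\beta'}$ has type at most $\tau$. Moreover,
\begin{multline}\label{NS}
|P_hZ^\beta Su|\lesssim(|u'|+|u''|)\sum_{\tau(\beta')\le\tau}|\partial Z^{\beta'}Su|
+|\partial Z^{\le n+1}u|\sum_{\tau(\beta')<\tau}|\partial Z^{\beta'}Su|\\
+|\partial Z^{\le n+1}u|^2+V\jr^{-1}|Z^{\le n-1}Su|+V|Z^{\le n}u| .
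\end{multline}
\end{lemma}

\proof
The first bound holds since $V$ is radial and $|\partial^kV|\lesssim V\jr^{-k}$. The quasilinear part of $N_\beta$ is a sum of terms $\partial Z^{\mu}u\,\partial^2Z^{\mu'}u$, where $|\mu|+|\mu'|\le n$, $|\mu'|<n$, and $\mu,\mu'$ together contain no more $\Omega$'s than $\beta$. If $\mu'=0$, $\mu=0$ or $Z^\mu=\partial$, the term belongs to the first sum of \eqref{N}. Otherwise $|\mu|<n$, and there are two cases. If $Z^\mu=\Omega$, then $\partial Z^{\mu'}$ has fewer $\Omega$'s than $Z^\beta$. If $|\mu|\ge2$, then $\partial Z^{\mu'}$ has order less than $n$. In both cases the term belongs to the second sum. A semilinear term belongs to the first sum if one factor is $u'$, and to the second otherwise.

For \eqref{NS}, we apply the same classification to
\[
(\partial_t^2-c_I^2\Delta+V)Su_I=(S+2)F_I-(2V+rV')u_I .
\]
\ebox

\subsection{Almost conservation laws}

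The following densities correspond to the last two integrals in \eqref{laws}, and $\sigma_1,\sigma_2$ are their fluxes:
\begin{gather*}
\rho_1:=\frac{3(\varphi+2)Y^2}{(1+\varphi+\varphi^2)^2},\qquad\sigma_1:=U_q^2,\\
\rho_2:=\varphi^{-7}Y_q^2,\qquad\sigma_2:=\int_0^Y2z(1-3az)^{-4/3}dz .
\end{gather*}
They are nonnegative when $\varphi>0$, and
\begin{equation}\label{rho1}
a^2\rho_1=1-aY-\varphi=\tfrac13(\varphi-1)^2(\varphi+2).
\end{equation}
With $\cD:=2\partial_p+bU\partial_q$, we put
\[
\cR_2:=\cD Y-\nu U_q\varphi^3,\qquad\cR_3:=\cD Y_q-\nu Y\varphi^3+4bU_qY_q .
\]
Since $\nu\varphi^3=\nu-3bY$, the function $\cR_k$ equals $\partial_q^k\cR$ up to terms in which $b$ or $\nu$ is differentiated.

\begin{lemma}\label{Cons}
If $1/M\le\varphi\le M$, $|bU|\le1$ and $\nu\lesssim1$, then for $j=1,2$
\begin{multline*}
|2\partial_p\rho_j+\partial_q(bU\rho_j-\nu\sigma_j)|\le C_M\Big\{(|Y|+|a|Y_q^2)|\cR_2|+|Y_q||\cR_3|\\
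+(|a'Y|+|b'U|+|\nu'|)(U_q^2+Y^2+Y_q^2)\Big\}.
\end{multline*}
\end{lemma}

\proof
Regard $\rho_j$ as a function of $Y$, $Y_q$ and $a$. Suppose first that $b,\nu$ are constant and $\cR_2=\cR_3=0$. We have $\partial_Y\varphi=-a\varphi^{-2}$, so $\cD\varphi=-bU_q\varphi$ and $\partial_Y\rho_1=(\varphi^{-2}-1)/a$. Hence
\begin{align*}
\cD\rho_1+bU_q\rho_1&=\frac{\nu U_q}a\{(\varphi-\varphi^3)+(1-aY-\varphi)\}=2\nu U_qY=\nu\partial_q\sigma_1,\\
\cD\rho_2+bU_q\rho_2&=2\nu YY_q\varphi^{-4}+(-8+7+1)bU_q\rho_2=\nu\partial_q\sigma_2 .
\end{align*}
These identities extend to $a=0$ by continuity. In general, the additional terms come from $\cR_2$, $\cR_3$ and the derivatives of $a,b,\nu$. They are bounded as stated, because
\begin{gather*}
|\partial_Y\rho_1|\le C_M|Y|,\qquad|\partial_Y\rho_2|\le C_M|a|Y_q^2,\\
|\partial_a\rho_1|+|\partial_a\rho_2|+|\partial_a\sigma_2|\le C_M|Y|(Y^2+Y_q^2).
\end{gather*}
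\ebox

Accordingly we define, for each component and each $\omega$,
\[
\cI(t):=\sum_{j=1,2}\int\chi\Big\{\Big(1-\frac{bU}2\Big)\rho_j+\frac\nu2\sigma_j\Big\}dr .
\]
We also put
\[
\Xi(\varphi):=\int_1^\varphi(z-1)(z+2)^{1/2}z^{-3/2}dz .
\]
This function vanishes at $\varphi=1$ and increases to infinity as $\varphi$ moves from $1$ to $0$ or to $\infty$.

\section{Continuity argument for Theorem \ref{T1}}

Put $2\theta:=\alpha^2/32$ if $\alpha=1$, and $2\theta:=\min\{\alpha^2/32,1-\alpha\}$ if $\alpha<1$. On $\Lambda$ we have
\begin{equation}\label{a}
|a|\lesssim\gamma^{-1},\qquad|a'|\lesssim\gamma^{-1}t^{-1-2\theta}.
\end{equation}

\begin{proposition}\label{Prop}
Let $0<\alpha\le1$, $0<\gamma\le\gamma_0$ and $A_0>0$. There are $\delta,\ep_0>0$ with the following property. Let the data be as in Theorem \ref{T1}, but with $\ep\le\min\{\ep_0,A_0\gamma\}$. Let $u$ be a smooth solution of \eqref{P} on $S_T$ such that
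\begin{equation}\label{B1}
\jx(|u'|+|u''|)\le\delta .
\end{equation}
Then the following estimates hold for $t\le T$ and every component.

(1) $\|\partial Z^{\le20}u(t)\|_{L^2(\R^3)}\lesssim\ep(1+t)^\theta$.

(2) $\jx|\partial Z^{\le14}u_I|\lesssim\ep(1+t)^{-\theta}$ outside $\Lambda_I'$.

(3) $|w_p|+|U_p|+t|\cR|\lesssim\ep t^{-\theta}$ on $\Lambda$.

(4) $\|U\|\lesssim\ep\gamma^{-1/2}$.

(5) If $t_0\ge1$ and $1/M\le\varphi\le M$ on $\Lambda\cap\{t_0\le t\le T\}$, then on this set
\begin{gather*}
\Xi(\varphi)\le C\gamma^{-2}\cI(t_0)+C_M\frac\ep\gamma t_0^{-\theta},\\
\jx(|u_I'|+|u_I''|)\le C_M\big(\cI(t_0)^{1/2}+\ep\gamma^{-1/2}\big).
\end{gather*}
Here $C$ is independent of $M$, and both constants are independent of $t_0$.
\end{proposition}

\subsection{Proof of Theorem \ref{T1}}

We use the standard local theory (see \cite[Section 6.4]{Ho} and \cite{Sogge}). A unique smooth solution exists and can be continued as long as $u'$ stays small and $\|(u,u')\|_{H^{20}}$ stays bounded.

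Take $A_0=1$, $t_0=1$ and $M=2$. If $c$ is small, the solution exists beyond $t=1$. At that time $|\varphi-1|\lesssim\ep/\gamma\le c$ and $\cI(1)\lesssim\ep^2$. Suppose that \eqref{B1} holds on $S_T$, and that $1/2\le\varphi\le2$ on each $\Lambda_I$ up to the time $T$. Then (2) and (5) give
\[
\Xi(\varphi)\le Cc,\qquad\jx(|u'|+|u''|)\le C\ep\gamma^{-1/2}\le Cc\gamma_0^{1/2}.
\]
For small $c$, both assumptions are strictly improved. By (1) and continuity, the solution is global.
\ebox

\subsection{Proof of Proposition \ref{Prop}}

We choose $\eta$, $\delta$ and $\ep_0$ small, in this order. We write $A\preceq B$ if $A\le C(1+t)^{C'\eta}B$ with an absolute constant $C'$. Only finitely many such $C'$ occur, and $\eta\le\theta$ is chosen so that $C'\eta\le\theta$ for all of them.

Let $c_*:=\min c_I/2$. In addition to \eqref{B1}, we assume
\begin{equation}\label{B2}
|\partial Z^{\le10}u|\le\delta\jr^{-1+\sqrt\delta}\ \mbox{ everywhere},\qquad
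|\partial Z^{\le10}u|\le\delta\jr^{-1-\eta}\ \mbox{ for }r\le c_*t .
\end{equation}
These bounds hold at $t=0$. We shall improve them in the proofs of (2) and (4), so that they hold on $S_T$ by continuity. For $t\le2$ the improvement follows from (1) and the Sobolev inequality.

\subsubsection{The proof of (1)}

On the support of $u$ we have $\jr\lesssim1+t$. Thus \eqref{B1} and \eqref{B2} give
\begin{align*}
|u'|+|u''|&\lesssim\delta\{(1+t)^{-1}+\jr^{-1-\eta}\},\\
|\partial Z^{\le10}u|&\lesssim\delta\{(1+t)^{-1+\sqrt\delta}+\jr^{-1-\eta}\}.
\end{align*}
Let $E_\tau$ and $E_{<\tau}$ be the sums of $E[Z^\beta u]$ over $\tau(\beta)\le\tau$ and over $\tau(\beta)<\tau$, where $|\beta|\le20$. In each product of the last sum in \eqref{N}, one factor has order at most $10$. Also $\|V\jr^{-1}v\|_{*,t}\lesssim E[v](t)$, since $\eta\le\alpha$. Lemmas \ref{LE} and \ref{Com} therefore give
\[
E_\tau(t)\lesssim\ep+\delta E_\tau(t)+\delta\int_0^t\frac{E_\tau(s)}{1+s}ds+(1+t)^{\sqrt\delta}E_{<\tau}(t),
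\]
with a constant independent of $\delta$. By the Gronwall inequality and induction on $\tau$, we get $E_\tau\lesssim\ep(1+t)^{C\sqrt\delta}$. Taking $C\sqrt\delta\le\eta$, we obtain
\begin{equation}\label{E}
E[Z^\beta u](t)\preceq\ep\qquad(|\beta|\le20).
\end{equation}
This proves (1).

Let $v=Z^\beta u_I$ with $|\beta|\le18$. By Lemma \ref{Sob} (1), and since $|w^\beta|\le r^{1/2}\|w^\beta_r\|_{L^2(dr)}$, we have
\begin{equation}\label{crude}
\jr|v'|+\jr^{1/2}|v|+\big\|\jr|v'|+|v|+V^{1/2}|w^\beta|\big\|_{L^2((0,\infty),dr)}\preceq\ep .
\end{equation}

We next repeat the induction for $Z^\beta Su$ with $|\beta|\le17$, using \eqref{NS}. In the second and third terms on the right of \eqref{NS}, we use $|\partial Z^{\le18}u|\preceq\ep\jr^{-1}$ and $\|\jr^{-1}v'\|_{*,t}\preceq E[v](t)$. For the last term, we use
\[
\|Vv\|_{*,t}\le\sup_{\jr\lesssim1+t}\big(\jr^{1+\eta/2}V^{1/2}\big)\,E[v](t)\preceq(1+t)^{1-\alpha/2}E[v](t).
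\]
The result is
\begin{equation}\label{ES}
E[Z^\beta Su](t)\preceq\ep(1+t)^{1-\alpha/2}\qquad(|\beta|\le17).
\end{equation}

\subsubsection{The proof of (2)}

Let $t\ge1$, $v=Z^\beta u_I$ and $\Sigma_t:=[t/2,t]\times\R^3$. Since $t\partial_tv=Sv-r\partial_rv$, the estimates \eqref{E} and \eqref{ES} give
\begin{equation}\label{vt}
\|\jr^{-1/2}v'\|_{L^2(\Sigma_t)}\preceq\ep,\qquad
\|\jr^{-3/2}\partial_tv\|_{L^2(\Sigma_t)}\preceq\ep t^{-\alpha/2}
\end{equation}
for $|\beta|\le17$. By the Sobolev inequality in time, for $|\beta|\le16$,
\begin{multline*}
\|\jr^{-1}v'(t)\|_{L^2(\R^3)}^2\lesssim t^{-1}\|\jr^{-1}v'\|^2_{L^2(\Sigma_t)}\\
+\|\jr^{-1/2}v'\|_{L^2(\Sigma_t)}\|\jr^{-3/2}\partial_tv'\|_{L^2(\Sigma_t)}\preceq\ep^2t^{-\alpha/2}.
\end{multline*}
Hence Lemma \ref{Sob} (1) shows that
\begin{equation}\label{time}
|v'|\preceq\ep t^{-\alpha/4}\qquad(|\beta|\le14).
\end{equation}

Now let $|\beta|\le15$. With $\Delta_\omega$ the Laplacian on $\mathbb S^2$, the equation reads
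\begin{equation}\label{1D}
-4w^\beta_{pq}+Vw^\beta=r^{-1}\Delta_\omega v+r[V,Z^\beta]u_I+rZ^\beta F_I .
\end{equation}
By \eqref{crude}, the norm of $w^\beta_{pq}$ in $L^2(\{r\ge R\},dr)$ is $\preceq\ep R^{-\alpha/2}$ for $R\ge1/2$. By \eqref{ES} and Lemma \ref{Sob} (1), the norm of $\partial_{t,r}Sw^\beta$ in $L^2(dr)$ is $\preceq\ep t^{1-\alpha/2}$. Thus Lemma \ref{Sob} (2) gives, for $1/2\le R\lesssim t$,
\begin{equation}\label{KS}
\|\partial_{t,r}w_p^\beta\|_{L^2(\{r\ge R\},dr)}+\|\partial_{t,r}^2w^\beta\|_{L^2(\{r\ge R\}\setminus\Lambda',dr)}\preceq\ep R^{-\alpha/2}.
\end{equation}
For $r\ge1$ outside $\Lambda'$, we apply the one dimensional Sobolev inequality on $[r/2,r]$ or on $[r,\infty)$, and find $|\partial_{t,r}w^\beta|\preceq\ep r^{-\alpha/4}$. Since $r|v'|\lesssim|\partial_{t,r}w^\beta|+|v|+|\Omega v|$, it follows that $|v'|\preceq\ep\jr^{-1-\alpha/4}$ outside $\Lambda'$.

We take the geometric mean of this bound and \eqref{time}, with the weights $1-\alpha/8$ and $\alpha/8$. As $(1+\alpha/4)(1-\alpha/8)\ge1$, we get
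\begin{equation}\label{off}
|\partial Z^{\le14}u_I|\preceq\ep\jr^{-1}t^{-2\theta}\quad\mbox{outside }\Lambda_I'.
\end{equation}
This proves (2). Since $\eta\le\theta$, it also improves \eqref{B2} for $u_I$ outside $\Lambda_I'$.

\subsubsection{The proof of (3)}

A derivative $\partial_{t,r}^k(rv)$ is a combination of $r\partial^kv$ and $\partial^{k-1}v$, with coefficients depending on $\omega$. So \eqref{crude} and \eqref{KS}, with $R=t/2$, give
\begin{equation}\label{good}
\|\partial_{t,r}^kw_p^\beta\|+\|\partial_{t,r}^{k+1}w^\beta\|_{L^2(\Lambda\setminus\Lambda',dr)}\preceq\ep t^{-\alpha/2}
\qquad(k\ge1,\ k+|\beta|\le15).
\end{equation}
By the Sobolev inequality, $|\partial_{t,r}^kw_p^\beta|\preceq\ep t^{-\alpha/4}$ on $\Lambda$ for $k\ge0$ and $k+|\beta|\le14$. Consequently the errors in Lemma \ref{Sob} (3) for $v=Z^\beta u_I$ satisfy
\begin{equation}\label{e}
|\partial_q^ke_j|+|\partial_q^ke_{lm}|+\|\partial_q^ke_{lm}\|\preceq\ep t^{-2\theta}\quad\mbox{on }\Lambda\qquad(k+|\beta|\le12).
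\end{equation}

Let $F_I^0=B_I^0+Q_I^0$ be the part of $F_I$ with $J=K=I$. By \eqref{1D},
\[
-2\cR=r^{-1}\Delta_\omega u_I+r(F_I-F_I^0)+rB_I^0+\Big(rQ_I^0-\frac GrUU_q\Big).
\]
On $\Lambda_I$, each term of $F_I-F_I^0$ has a factor to which \eqref{off} applies. By \eqref{hyp} and Lemma \ref{Sob} (3), each of the last two terms is $r^{-1}$ times a sum of products with a factor $e_j$ or $e_{lm}$. Hence \eqref{crude} and \eqref{e} give
\[
|\cR|+\|\partial_q^2\cR\|+\|\partial_q^3\cR\|\preceq\ep t^{-1-2\theta}.
\]
This proves (3). The $k$-th derivatives of $b$ and $\nu$ are $O(t^{-1-k})$ and $O(t^{-\alpha-k})$, and $\|w\|\preceq\ep t$. Therefore we also have
\begin{equation}\label{R}
\|\cR_2\|+\|\cR_3\|\preceq\ep t^{-1-2\theta}.
\end{equation}

\subsubsection{The proof of (4)}

Put $\ep_1:=\ep\gamma^{-1/2}$, so that $\ep\lesssim\ep_1\le(A_0\ep)^{1/2}$. Fix $\omega$. For $|\beta|\le11$ we use the energy along the ray,
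\[
\cE_\beta(t):=\sum_I\int_0^\infty\{(\partial_tw_I^\beta)^2+c_I^2(\partial_rw_I^\beta)^2+V(w_I^\beta)^2\}dr .
\]
With $v_I=Z^\beta u_I$, we have
\begin{equation}\label{dE}
\frac12\frac{d\cE_\beta}{dt}=\sum_I\int_0^\infty\partial_tv_I\,\{c_I^2\Delta_\omega v_I+r^2[V,Z^\beta]u_I+r^2Z^\beta F_I\}dr .
\end{equation}
Call a term \emph{negligible} if the integral of its absolute value over $[t/2,t]$ is $\preceq\ep_1^2t^{-2\theta}$. By dyadic summation, such a term contributes $O(\ep_1^2)$ to $\cE_\beta$.

The first two terms in \eqref{dE} are bounded by $C\int\jr^{1-\alpha}|\partial_tv||Z^{\le13}u|dr$. By Lemma \ref{Sob} (1), their integral over $[t/2,t]$ is at most a constant times
\[
\|\jr^{-(1+\alpha)/2}\partial_tZ^{\le13}u\|_{L^2(\Sigma_t)}\,\|\jr^{-(1+\alpha)/2}Z^{\le15}u\|_{L^2(\Sigma_t)}
\preceq\ep t^{-\alpha^2/4}\cdot\ep\gamma^{-1/2}.
\]
Here we interpolated the two bounds in \eqref{vt} for the first factor, and used the last term of $E[\cdot]$ for the second. So these terms are negligible.

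The contribution of $Z^\beta F_I-\chi_IZ^\beta F_I^0$ is cubic. At every point, one of its three factors is evaluated outside its own cone $\Lambda'$. We bound that factor by \eqref{off}, and the other two by \eqref{vt} and Lemma \ref{Sob} (1). This contribution is also negligible.

There remains $\chi_IZ^\beta F_I^0$. By \eqref{e}, its principal part contributes, up to a negligible term and a constant factor,
\[
\int\chi\frac GrU\,w^\beta_tw^\beta_{qq}\,dr .
\]
We have
\[
2w^\beta_tw^\beta_{qq}=-\partial_r(w^\beta_q)^2+2w^\beta_pw^\beta_{qq}+2w^\beta_qw^\beta_{pq}.
\]
The last two terms give negligible contributions by \eqref{good} and the pointwise bound for $w_p^\beta$. In the first we integrate by parts. Since $|U|+|U_r|\lesssim\delta$ by \eqref{B1}, the result is $O(\delta\cE_\beta/t)$.

When $\beta=0$ we can do better. Then $w_q=U$, and
\[
-\int\chi\frac GrU\,\partial_r(U^2)\,dr=\frac23\int\partial_r\Big(\frac{\chi G}r\Big)U^3dr
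\]
is negligible. The only other term is that of $B_I^0$, which is negligible by \eqref{hyp} and \eqref{e}. Thus $\cE_0\lesssim\ep_1^2$, which proves (4).

We now complete the improvement of \eqref{B2}. Let $\cE_\tau(t)$ be $\ep_1^2$ plus the supremum over $[1,t]$ of $\sum_{\tau(\beta)\le\tau}\cE_\beta$, and define $\cE_{<\tau}$ similarly. By \eqref{crude}, $\|Z^{\le12}u\|\preceq\ep_1t^{-1+\alpha/2}$. Hence
\[
\|r\partial Z^\beta u_I\|^2\lesssim\cE_\beta+\ep_1^2 .
\]
We apply \eqref{N}, whose proof also holds for $F_I^0$ with $u$ replaced by $u_I$. For the first factor in its last sum, the Sobolev inequality on $\Lambda$ gives
$r|\partial Z^{\beta'}u_I|\lesssim\cE_{<\tau}^{1/4}\cE_\tau^{1/4}$. Therefore, by Young's inequality,
\begin{align*}
\cE_\tau(t)&\lesssim\ep_1^2+\int_1^t\big(\delta\cE_\tau+\cE_{<\tau}^{3/4}\cE_\tau^{3/4}\big)\frac{ds}s\\
&\lesssim\ep_1^2+\int_1^t\big(\delta\cE_\tau+\delta^{-3}\cE_{<\tau}^3\big)\frac{ds}s .
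\end{align*}
By the Gronwall inequality and induction, $\cE_\tau\le C_\delta\ep_1^2t^{C\delta}$ with $C$ independent of $\delta$. It follows that
\[
r|\partial Z^{\le10}u_I|\le C_\delta\ep_1t^{C\delta}\quad\mbox{on }\Lambda_I .
\]
If $C\delta\le\sqrt\delta$ and $\ep_0$ is small, this and \eqref{off} improve \eqref{B2} by a factor $1/2$.

\subsubsection{The proof of (5)}

By \eqref{crude}, the functions $U$, $U_q$, $Y$ and $Y_q$ are $\preceq\ep$ in both $L^2(dr)$ and $L^\infty$ on $\Lambda$. In particular $|bU|\le1$. We multiply the divergence in Lemma \ref{Cons} by $\chi$ and integrate in $r$. The right-hand side is estimated by \eqref{a}, \eqref{R} and $\ep\le A_0\gamma$. The terms with derivatives of $\chi$ are $O(1/t)$ times integrals over $\Lambda\setminus\Lambda'$, which are estimated by \eqref{good}. We obtain $|d\cI/dt|\le C_M\ep^2t^{-1-\theta}$, and hence
\begin{equation}\label{I}
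\frac12\int\chi(\rho_1+\rho_2)dr\le\cI(t)\le\cI(t_0)+C_M\ep^2t_0^{-\theta}.
\end{equation}

On $\Lambda\setminus\Lambda'$, \eqref{off} gives $\Xi(\varphi)\le C_M|aY|\le C_M(\ep/\gamma)t^{-\theta}$. On $\Lambda'$ we have
\[
\varphi_r=-\varphi^{-2}(aY_q+aY_p+a'Y).
\]
So, by \eqref{rho1},
\[
|\partial_r\Xi(\varphi)|\le\sqrt3\,a^2(\rho_1\rho_2)^{1/2}+C_M|aY|\,(|aY_p|+|a'Y|).
\]
We integrate this from the edge of $\Lambda'$, and use \eqref{a}, \eqref{good} and \eqref{I}. This gives the first estimate in (5).

Finally, \eqref{I} bounds $Y$ in $L^2(\Lambda',dr)$ by $C_M(\cI(t_0)^{1/2}+\ep)$. By \eqref{good}, the same bound holds for $U_{rr}=Y+2U_{pq}+U_{pp}$. Together with (4) and the Sobolev inequality, this gives
\[
|U|+|U_r|\le C_M(\cI(t_0)^{1/2}+\ep_1)\quad\mbox{on }\Lambda'.
\]
The second estimate in (5) now follows from (2), (3), \eqref{e} and Lemma \ref{Sob} (3).
\ebox

\section{Several estimates for Theorems \ref{T2} and \ref{T3}}

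From now on $D=1$, $c_1=1$, $B=0$, and the data are $(\ep f,\ep g)$.

\subsection{Transport equations near the front}

Fix $\omega$, a large time $t_0$, and $X_1<R_0$. Given a $C^1$ function $\lambda(t,r)$ equal to $1$ for $r\ge t+R_0$, let $\Gamma$ be the part of $\{t_0\le t\le T\}$ between the front $r=t+R_0$ and the integral curve of $\partial_t+\lambda\partial_r$ through $(t_0,t_0+X_1)$. We shall use the relations
\begin{equation}\label{tr}
\begin{gathered}
(\partial_t+\lambda\partial_r)U=\frac V2w+O(\ep t^{-1-\theta}),\\
\lambda=1+\frac G{2t}U+O(\ep t^{-1-\theta}),\qquad w_r=U+O(\ep t^{-\theta}),
\end{gathered}
\end{equation}
as long as
\begin{equation}\label{B3}
|r-t|\le A_1,\qquad|U|+|w|\le A_1\ep\quad\mbox{in }\Gamma .
\end{equation}
The constants in \eqref{tr} may depend on $A_1$, but not on $t_0$. If $\alpha=1$, $\gamma=\kappa\ep$ and \eqref{B1} holds, then \eqref{tr} follows from Proposition \ref{Prop} (3), with $\lambda=1+bU$.

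For radial solutions, \eqref{B1} is not needed if $U$ is slightly modified. With $Q$ as in \eqref{iso}, the equation is
\[
(1-k_1u_t)u_{tt}-k_3u_ru_{tr}-(1+k_2u_t)u_{rr}=\frac2r(1+k_2u_t)u_r-Vu .
\]
For small $u'$, this is a strictly hyperbolic $2\times2$ system for $(u_t,u_r)$. It has smooth Riemann invariants $z_\pm=u_t\mp u_r+O(|u'|^2)$, and its speeds are $\lambda_-=-1+O(|u'|)$ and
\[
\lambda_+=1+\tfrac12\{(k_1+k_2)u_t-k_3u_r\}+O(|u'|^2).
\]

\begin{lemma}\label{Rad}
Let $\alpha\ge1$, and let $u$ be a smooth radial solution. Put $\lambda:=\lambda_+$ and $U:=-rz_+/2$. Assume \eqref{B3}, and assume $|rz_-|\le A_1\ep/t_0$ on $\Gamma\cap\{t=t_0\}$. If $t_0$ is large and $\ep$ is small, then $|u'|\lesssim\ep/t$ in $\Gamma$, and \eqref{tr} holds with $\theta=1$.
\end{lemma}

\proof
Since $2u_r=z_--z_++O(|u'|^2)$, we have
\[
(\partial_t+\lambda_\pm\partial_r)(rz_\pm)=\pm z_\mp-Vw+O(|u'|^2+V|w||u'|).
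\]
As long as $|rz_-|\le\ep$, the right-hand sides are $O(\ep/t)$. A backward integral curve of $\partial_t+\lambda_-\partial_r$ stays in $\Gamma$ until it meets the front or $t=t_0$, which takes a time $O(A_1)$. Thus $|rz_-|\lesssim\ep/t$, and this bound persists by continuity. Now the equation for $rz_+$ gives the first relation in \eqref{tr}. The other two follow from $u_r=U/r+O(\ep t^{-2})$ and $u_t=-U/r+O(\ep t^{-2})$.
\ebox

\subsection{Crossing of characteristics}

In the next lemma $b$ and $\nu$ are constants. The system \eqref{Lag} is the reduced Ostrovsky equation in Lagrangian coordinates. The proof is given in the appendix.

\begin{lemma}\label{Break}
Let $b\ne0$ and $\nu>0$. Let $W_0$ be smooth and supported in $[-R_0,R_0]$, and suppose that $1-3(b/\nu)W_0'''$ takes a negative value. Then there are $s_1>0$, $X_1<R_0$ and a smooth solution on $[0,s_1]\times[X_1,R_0]$ of
\begin{equation}\label{Lag}
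\begin{gathered}
\bar q_s=b\bar U,\qquad\bar U_s=\nu\bar W,\qquad\bar W=-\int_X^{R_0}\bar U\bar q_X\,dX',\\
\bar q(0,X)=X,\qquad\bar U(0,X)=W_0'(X),
\end{gathered}
\end{equation}
such that $\bar q_X(s_1,X_1)<0$.
\end{lemma}

\section{Continuity arguments for Theorems \ref{T2} and \ref{T3}}

We use the following consequence of the local theory. For fixed $t_0$, as $\ep\to0$, the function $u/\ep$ converges in $C^\infty(S_{t_0})$ to the solution of the linear problem. When $\gamma=\kappa\ep$, the limit is the free wave $u^0$. We always choose $t_0$ large first, and then $\ep$ small.

\subsection{Proof of Theorem \ref{T2} (1)}

Since $\kappa>\kappa_*$, the function $\varphi_\infty:=(1-3G\cF_{qqq}/\kappa)^{1/3}$ takes its values in a compact subset of $(0,\infty)$. By \eqref{Fried}, for large $t_0$ and small $\ep$, the function $\varphi(t_0)$ is uniformly close to $\varphi_\infty$, and $\cI(t_0)\le A_2\ep^2$. Here $A_2$ is independent of $t_0$.

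Let $C$ be the constant in Proposition \ref{Prop} (5). Choose $M$ so that $2/M<\varphi_\infty<M/2$ and
\[
\Xi(M^{\pm1})>CA_2\kappa^{-2}+1 .
\]
Then choose $t_0$ so large that the term with $C_M$ in the bound for $\Xi(\varphi)$ is less than $1$.

Suppose that \eqref{B1} holds on $S_T$, and that $1/M\le\varphi\le M$ on $\Lambda$ for $t_0\le t\le T$. Then (2) and (5) give $1/M<\varphi<M$ and $\jx(|u'|+|u''|)\lesssim\ep^{1/2}$. For small $\ep$ both assumptions are improved, and the solution is global.
\ebox

\subsection{Proof of Theorem \ref{T2} (2) and (3)}

Choose $\omega$ so that $3G(\omega)\cF_{qqq}(\cdot,\omega)>\kappa$ somewhere. We apply Lemma \ref{Break} with $b=G(\omega)/2$, $\nu=\kappa/2$ and $W_0=\cF(\cdot,\omega)$. Put $T:=t_0e^{s_1/\ep}$.

Suppose that a smooth solution exists on $S_T$, and that it either satisfies \eqref{B1} or is radial with $Q$ isotropic. Take $A_1$ larger than $1+\sup(|\bar q|+|\bar U|+|\bar W|)$. In the radial case $(ru^0)_p=0$ near the front for large $t$. So, after enlarging $A_1$, the assumption on $z_-$ in Lemma \ref{Rad} holds. In both cases, then, \eqref{tr} holds as long as \eqref{B3} does.

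Put $s:=\ep\log(t/t_0)$. Let $\tilde q$, $\tilde U$, $\tilde W$ be the values at the time $s$ of $r-t$, $U/\ep$, $w/\ep$ on the integral curve of $\partial_t+\lambda\partial_r$ through $(t_0,t_0+X)$. These curves do not cross, so $\tilde q$ is increasing in $X$. By \eqref{tr},
\begin{gather*}
\tilde q_s=b\tilde U+O(t^{-\theta}),\qquad\tilde U_s=\nu\tilde W+O(\ep^{-1}t^{-\theta}),\\
\tilde W=-\int_X^{R_0}\tilde U\,d\tilde q+O(t^{-\theta}).
\end{gather*}
Note that $\int_0^{s_1}\ep^{-1}t^{-\theta}ds\lesssim t_0^{-\theta}$. Put $m(s):=\sup_X(|\tilde q-\bar q|+|\tilde U-\bar U|)$, and write
\[
\int\tilde U\,d\tilde q-\int\bar U\,d\bar q=\int(\tilde U-\bar U)\,d\tilde q+\int\bar U\,d(\tilde q-\bar q).
\]
We use the monotonicity of $\tilde q$ in the first integral on the right, and integrate by parts in the second. This gives $|\tilde W-\bar W|\lesssim m+t_0^{-\theta}$.

By the Gronwall inequality, $m(s)\lesssim m(0)+t_0^{-\theta}$. By \eqref{Fried}, the right-hand side is as small as we please when $t_0$ is large and $\ep$ is small. Hence \eqref{B3} persists up to $s=s_1$, and the increasing function $\tilde q(s_1,\cdot)$ is arbitrarily close to $\bar q(s_1,\cdot)$. This contradicts $\bar q_X(s_1,X_1)<0$. We may take $A=s_1+1$.
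\ebox

\subsection{Proof of Theorem \ref{T3}}

Let $R_0=1$ and $f=0$. Let $g\ne0$ be radial and supported in $1-\ell\le r\le1$, with $Gg\le0$ and $\ell$ small. For the linear problem, $w=ru$ solves $4w_{pq}=Vw$, with $w_q=-rg/2$ at $t=0$.

In the strip $q\ge1-\ell$, integration along the lines $p=\mathrm{const}$ gives $|w|\le\ell\sup|w_q|$. Since $\alpha>1$, the potential is integrable along the lines $q=\mathrm{const}$. Hence $w_q$ changes along these lines by at most $C\ell\sup|w_q|$. For small $\ell$, therefore, $w_q$ and $w$ are bounded in the strip, and there are $X_1\in(1-\ell,1)$ and $c_0>0$ such that $Gw_q\ge3c_0$ on the whole line $q=X_1$. Another integration along $p=\mathrm{const}$ gives $w_p=O(t^{-\alpha})$ for large $t$.

Consequently, for large $t_0$ and small $\ep$, the nonlinear solution satisfies the assumptions of Lemma \ref{Rad} at $t=t_0$, with $A_1$ independent of $t_0$. It also satisfies $GU\ge2c_0\ep$ at $(t_0,t_0+X_1)$.

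Since $V|w|\lesssim\ep t^{-\alpha}$, \eqref{tr} shows that $U$ changes by $O(\ep t_0^{-\min\{1,\alpha-1\}})$ along the integral curves. Thus $GU\ge c_0\ep$ and $\lambda-1\ge c_0\ep/(4t)$ on the rear boundary of $\Gamma$. With the last relation in \eqref{tr}, this shows that \eqref{B3} persists if $A_1$ was taken large. The rear boundary then meets the front before the time $t_0e^{4/(c_0\ep)}$. Both are integral curves of $\partial_t+\lambda\partial_r$, so the solution cannot be smooth up to that time.
\ebox

\section{Appendix}

We prove Lemma \ref{Break}. The breaking criterion was put forward by Grimshaw, Helfrich and Johnson \cite{GHJ}, and the equation for the Jacobian used below comes from \cite{GHJ,GP}. We include a proof because we need to continue the solution slightly past the breaking time. We omit the bars, and put $\mu:=q_X$.

\subsection{The Jacobian cannot stay positive}

Where $\mu>0$, we may use $q$ as a coordinate. Then
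\[
\partial_s|_qU+bUU_q=\nu W,\qquad W_q=U .
\]
Put $\Phi:=1-3(b/\nu)U_{qq}$. For fixed $X$ we have $\mu_s=bU_q\mu$ and $\Phi_s=-3bU_q\Phi$. Hence $\Phi\mu^3=\Phi_0(X):=1-3(b/\nu)W_0'''(X)$, and $\psi:=\log\mu$ satisfies
\[
\psi_{sX}=b\mu U_{qq}=\frac\nu3\big(e^\psi-\Phi_0e^{-2\psi}\big).
\]

Choose $0<c_0\le1$ and an interval $[X_0-\ell,X_0+\ell]\subset(-R_0,R_0)$ on which $\Phi_0\le-c_0$. Put $\psi_\pm:=\psi(s,X_0\pm\xi)$ for $0\le\xi\le\ell$, and put $H:=\psi_+-\psi_-$ and $k:=\nu c_0/3$. Then $H$ vanishes for $s=0$ and for $\xi=0$, and
\[
H_{s\xi}\ge k\big(e^{\psi_+}+e^{-2\psi_-}\big)\ge ke^{2H/3}.
\]
The corresponding equation, with the same boundary values, has the solution $-3\log(1-ks\xi/3)$. By monotone Picard iteration, $H$ is at least as large as this function. Therefore no smooth solution of \eqref{Lag} has $\mu>0$ on $[0,s_*]\times[-R_0,R_0]$, where $s_*:=3/(k\ell)$.

\subsection{Continuation past the first zero}

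For $L>R_0$, put
\[
K:=2\|W_0'\|_{L^2}(L+R_0)^{1/2},\qquad\sigma:=|b|(\sup|W_0'|+2\nu Ks_*).
\]
Since $\sigma=O(L^{1/2})$, we can fix $L$ with $L>R_0+2\sigma s_*$. Let $\zeta$ be a smooth function with $\zeta(W)=W$ for $|W|\le K$, $|\zeta|\le2K$ and $|\zeta'|\le1$.

We solve \eqref{Lag} on $-L\le X\le R_0$, with $U_s=\nu\zeta(W)$ as the second equation. This is an ordinary differential equation for $(q,U)$ in $C^n\times C^n$, for each $n\ge1$. The function $U$ grows at most linearly in $s$, and
\begin{equation}\label{mu}
\mu_s=bU_X,\qquad(U_X)_s=\nu\zeta'(W)U\mu .
\end{equation}
These equations and their $X$-derivatives are linear in the highest derivatives. So the solution is smooth and exists for all $s\ge0$. Moreover $|q_s|\le\sigma$ for $s\le s_*$.

For $s\le s_*$, let $X(s)$ be the largest root of $q(s,X)=-L+\sigma s$. It is nondecreasing in $s$, and $X(s)<-R_0$ by the choice of $L$. Let $s_0\in(0,s_*]$ be maximal such that $\mu>0$ and $|W|<K$ on $[X(s),R_0]$ for all $s<s_0$. In this region, in the coordinates $(s,q)$,
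\[
\partial_s(U^2)+\partial_q\Big(\frac23bU^3-\nu W^2\Big)=0 .
\]
Consequently
\[
\frac d{ds}\int_{-L+\sigma s}^{R_0}U^2dq=\Big(\frac23bU^3-\nu W^2-\sigma U^2\Big)\Big|_{q=-L+\sigma s}\le0 .
\]
By the Schwarz inequality, $|W|\le K/2$ in the region.

Put $X_*:=\lim_{s\uparrow s_0}X(s)$. If $\mu(s_0,\cdot)$ were positive on $[X_*,R_0]$, maximality would force $s_0=s_*$, contrary to the previous subsection. Hence $\mu(s_0,X_1)=0$ for some $X_1\in[X_*,R_0]$. We have $X_1<R_0$, because $\mu(s,R_0)=1$.

For fixed $X$, \eqref{mu} is a linear system, so $\mu$ and $\mu_s$ cannot vanish together. Thus $\mu(s_1,X_1)<0$ for $s_1$ slightly larger than $s_0$. By continuity, $|W|<K$ on $[0,s_1]\times[X_1,R_0]$, and the solution satisfies \eqref{Lag} there.
\ebox

\end{document}
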